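\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{assumption}{Assumption}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Exd}{\mathbb{E}}
\newcommand{\probd}{\mathbb{P}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\dd}{\m\mathrm{d}}
\newcommand{\m}{\,}
\newcommand{\bG}{\beta_{\mathrm{G}}}
\newcommand{\Ed}{\mathcal{E}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Griffiths singularities without dilution]{Griffiths singularities without dilution: the random-bond Ising model in two and three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the nearest-neighbour Ising ferromagnet on $\Z^2$ and $\Z^3$, at zero field, with i.i.d.\ couplings taking two strictly positive values. We prove that the quenched free energy is not analytic in the temperature at the Griffiths temperature, that is, at the critical temperature of the homogeneous model with the larger coupling. This holds for every concentration of strong bonds outside a set of zero logarithmic capacity. At that temperature the system is paramagnetic, averaged correlations decay exponentially and the free energy is $C^\infty$. The result extends to almost every law on any finite set of couplings and, in two dimensions, to the other end of the Griffiths region. No coupling needs to vanish and no circle theorem is used. We show that analyticity in the temperature would propagate, by a quasi-analyticity argument, from a non-polar set of concentrations down to concentration zero, where the contributions of the rare regions can be separated and cannot cancel.
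\end{abstract}

\maketitle
\tableofcontents

\section{The random-bond Ising model and its Griffiths region}

\subsection{The random-bond Ising model}
Let $d\ge2$ and let $\Ed$ be the set of nearest-neighbour edges of $\Z^d$. Distances are measured in the supremum norm, $\Lambda_n(x)$ is the set of sites within distance $n$ of $x$, and $\Lambda_n:=\Lambda_n(0)$. For a spin configuration $\sigma\in\{-1,1\}^{\Z^d}$ and $e=\{x,y\}\in\Ed$ put $\sigma_e:=\sigma_x\sigma_y$. Given an inverse temperature $\beta>0$ and couplings $J:=\{J_e\}_{e\in\Ed}$, the partition function is
\[
Z_{n,\beta}(J):=\sum_{\sigma\in\{-1,1\}^{\Lambda_n}}\exp\Big\{\beta\sum_{e\subset\Lambda_n}J_e\sigma_e\Big\}.
\]

\begin{assumption}\label{as:mu}
The couplings are i.i.d.\ under $\probd$. Their law $\mu$ is not a Dirac mass and has compact support in $[0,\infty)$, with maximum $J_*$.
\end{assumption}

By subadditivity the quenched \emph{free energy}
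\[
f_\mu(\beta):=\lim_{n\uparrow\infty}\frac1{|\Lambda_n|}\Exd\big[\log Z_{n,\beta}\big]
\]
exists. Let $K_c=K_c(d)$ be the critical value of $\beta J$ for the homogeneous model and set
\[
\bG:=K_c/J_*\,,\qquad \bar\beta:=\sup\big\{\beta>0:\Exd[\tanh\beta J_e]<\tanh K_c\big\}\in(\bG,\infty]\,.
\]
The number $1/\bG$ is the \emph{Griffiths temperature}. The next statement, which is of a classical kind, shows that no phase transition in the usual sense takes place there.

\begin{proposition}\label{prop:smooth}
The function $f_\mu$ is real analytic on $(0,\bG)$. For $\beta<\bar\beta$ the Gibbs state is almost surely unique and the averaged two-point function decays exponentially. Moreover, $f_\mu$ is $C^\infty$ on $(0,\bar\beta)$, of Gevrey class $d+1$: for every compact $H\subset(0,\bar\beta)$ there is $c>0$ such that $\sup_H|f_\mu^{(r)}|\le c^r(r!)^{d+1}$ for all $r\ge1$.
\end{proposition}

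On the other hand, a typical sample contains arbitrarily large regions in which all couplings are close to $J_*$, and these regions order at $\bG$. Since the work of Griffiths \cite{Gr} it has been expected that they destroy analyticity, so that $\bG$, and not the Curie point, is the end of the analytic high-temperature phase (see \cite{Br}).

The starting point of this paper is the study of the pinning model by Giacomin and Zamparo \cite{GZ}, who deduce Gevrey regularity of a quenched free energy from correlation estimates. In \cite[Remark 1.1]{GZ} they point out that failure of analyticity is unproved for most disordered models, and they identify the obstacle: unless the system is diluted, a rare region cannot be detached from its surroundings. We remove this obstacle for the basic lattice example.

\subsection{The main results}
We say that $\mu$ is \emph{singular} if the restriction of $f_\mu$ to $(0,\bG)$ has no analytic continuation to a neighbourhood of $\bG$. In that case $f_\mu$ is not analytic at $\bG$. A set is \emph{polar} if it has zero logarithmic capacity. Polar sets have Hausdorff dimension zero, hence Lebesgue measure zero \cite{Ra}.

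\begin{theorem}\label{th:main}
Let $d\in\{2,3\}$ and $0<J_0<J_*$. There is a polar set $\mathcal N\subset(0,1)$ such that the law $(1-p)\delta_{J_0}+p\,\delta_{J_*}$ is singular for every $p\in(0,1)\setminus\mathcal N$.
\end{theorem}

There is no smallness condition: $J_0$ may be arbitrarily close to $J_*$, and the strong bonds may percolate. The singularity also survives the addition of an arbitrary third component.

\begin{theorem}\label{th:mixture}
Let $d\in\{2,3\}$, let $\mu$ be singular and let $\nu$ be any probability measure on $[0,J_*]$. Then $(1-q)\mu+q\nu$ is singular for all $q\in(0,1)$ outside a polar set. In particular, given a finite subset of $(0,\infty)$ with at least two elements, Lebesgue-almost every law on that set is singular.
\end{theorem}

In two dimensions we can also reach the other end of the Griffiths region.

\begin{theorem}\label{th:2d}
Let $d=2$, $0<J_0<J_*$ and $\mu=(1-p)\delta_{J_0}+p\,\delta_{J_*}$. For all $p\in(0,1)$ outside a polar set, $f_\mu$ is analytic on $(0,K_c/J_*)\cup(K_c/J_0,\infty)$, and at each of the points $K_c/J_*$ and $K_c/J_0$ it is $C^\infty$ but not analytic.
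\end{theorem}

\subsection{Further comments on the results and comparisons with earlier work}
\begin{enumerate}
\item The classical proofs of Griffiths singularities \cite{Gr,Su,Fr} concern the dependence on the \emph{magnetic field}. They rest on the Lee--Yang theorem, which confines the zeros of the partition function to a curve. Nothing similar is available for the temperature. A large literature shows instead that rare regions do not prevent decay of correlations or smoothness \cite{OPG,FI,DKP}, and Proposition~\ref{prop:smooth} belongs to this line, as does \cite[Theorem 1.1]{GZ}. For systems without dilution, singularities were predicted for the pinning model in \cite{KM}. They were established for a toy version of it in \cite{GG}, and for a continuum approximation of the layered Ising model in \cite{CGG}. We know of no published proof for a lattice model with i.i.d.\ positive couplings in dimension $d\ge2$.

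\smallskip
\item It is not enough to show that zeros of partition functions approach $\bG$. The logarithmic potential of a distribution of zeros may continue analytically across its support, as the uniform distribution on a disc shows. To exclude such cancellations we expand the free energy in powers of $p$. If $k$ is the least number of strong bonds that can produce a zero in a given disc, then all the singularities of the coefficient of $p^k$ in that disc have the same sign (Section~\ref{sec:zero}).

\smallskip
\item The main difficulty is to connect a fixed $p>0$ with $p=0$. Without dilution a rare region interacts with a surrounding layer whose thickness grows with its size, and we do not know that $f_\mu(\bG)$ is analytic in $p$. We prove instead that at $\beta=\bG-\epsilon$ the energy is analytic in $\sqrt p$ in a strip of width of order $1/\log(1/\epsilon)$ (Section~\ref{sec:conc}). Each use of this strip moves $p$ by a small step and costs a constant factor in the radius of analyticity in $\beta$. The steps add up like the harmonic series, so $p=0$ is reached with a positive radius (Section~\ref{sec:transport}). In dimension $d$ our estimate gives the width $[\log(1/\epsilon)]^{-(d-1)/2}$, and this is why we need $d\le3$.

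\smallskip
\item Several tools are borrowed. The sampler of Section~\ref{sec:conc} is a form of coupling from the past \cite{PW,BS}. Deducing analyticity from exponential tails of an explored volume goes back to Kesten \cite{Ke}; see \cite{Ott,DG} for homogeneous Ising and random-cluster models. A single step of the propagation is a quantitative form of the theorems of Bernstein and Siciak on separately analytic functions \cite{Si}, and the divergence of the sum of the steps is a Denjoy--Carleman condition. An essential input is the correlation inequality of Ding, Song and Sun \cite{DSS}.

\smallskip
\item We do not prove that $\mathcal N$ is empty. Nor do we treat the interior of the Griffiths region, laws without atoms, $d\ge4$, or the pinning model itself.
\end{enumerate}

\subsection{Organization of the rest of the paper}
Section~\ref{sec:basic} collects mixing estimates and proves Proposition~\ref{prop:smooth}. Section~\ref{sec:conc} establishes analyticity in the concentration, and Section~\ref{sec:transport} uses it to transport analyticity in the temperature to concentration zero. Section~\ref{sec:zero} shows that analyticity fails there and proves the three theorems.

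\section{Some basic facts}\label{sec:basic}

\subsection{A common setting}
We write $D(r):=\{z\in\mathbb C:|z|<r\}$. Constants $c,C>0$ may change from line to line. We often use the \emph{two-constants theorem} \cite{Ra} in the following form. If a holomorphic function on a disc is bounded by $L$, and by $l\le L$ on a subinterval of the real diameter, then on each compact subset it is bounded by $l^aL^{1-a}$. Here $a>0$ depends only on the geometry, up to scaling.

In order to cover both ends in Theorem~\ref{th:2d}, we let the weight of a configuration be $\exp\{\sum_eK_e\sigma_e\}$ with $K_e:=K(\lambda,J_e)$, where $\lambda$ measures the distance from the Griffiths point.

\begin{assumption}\label{as:K}
The couplings range in a compact set $\mathcal X$ with a distinguished point $J_*$. The function $K$ is bounded and continuous on $D(2\lambda_1)\times\mathcal X$ for some $\lambda_1>0$, and holomorphic in $\lambda$. For real $\lambda$ we have $0\le K(\lambda,J)\le K(\lambda,J_*)$, the second inequality being strict if $J\ne J_*$. Finally, $K(0,J_*)=K_c$ and $K(\lambda,J_*)\le K_c-c\lambda$ for $\lambda\in[0,\lambda_1]$.
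\end{assumption}

The main example is $K(\lambda,J)=(\bG-\lambda)J$ with $\mathcal X=[0,J_*]$. Let $\Ed_0$ consist of the $d$ edges that leave the origin in the positive directions. When the Gibbs state $\langle\cdot\rangle$ is almost surely unique, the $\lambda$-derivative of the free energy is
\begin{equation}\label{eq:m}
m_\mu(\lambda):=\sum_{e\in\Ed_0}\Exd\big[\partial_\lambda K_e\,\langle\sigma_e\rangle\big]\,.
\end{equation}
We call $\mu$ \emph{regular} if $m_\mu$ extends holomorphically from $(0,r)$ to $D(r)$ for some $r>0$. In the main example, regular means not singular.

\subsection{Decay of the boundary influence}
For a finite $V\subset\Z^d$ let $\partial V$ be its outer boundary and let $\langle\cdot\rangle_V^\eta$ be the Gibbs measure in $V$ with boundary condition $\eta$. Put
\[
\theta_n(x):=\langle\sigma_x\rangle^+_{\Lambda_n(x)}\,.
\]
By Griffiths' inequalities $\theta_n(x)$ increases with the $K_e$. We write $\theta_n^K$ when all of them equal $K$.

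The \emph{monotone sampler} of $V$ draws the spins of $V$ one at a time, in a fixed order, each from its conditional law given $\eta$ and the spins already drawn, using one independent uniform variable per site. By the FKG inequality its output has law $\langle\cdot\rangle_V^\eta$ and is increasing in $\eta$.

\begin{lemma}\label{lem:DSS}
Let $x\in V$ and let $F\subset\partial V$ contain $\partial V\cap\Lambda_n(x)$. Fix the boundary spins on $F$ arbitrarily. With probability at least $1-\theta_n(x)$, the output of the monotone sampler at $x$ is the same for all values of the remaining boundary spins.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:DSS}]
Ding, Song and Sun \cite[Theorem 1.1]{DSS} prove that, for a ferromagnetic Ising model on a finite graph and external fields $g$ with values in $[-\infty,\infty]$ and $h$ with values in $[0,\infty)$,
\[
\langle\sigma_x\rangle_{g+h}-\langle\sigma_x\rangle_{g-h}\le\langle\sigma_x\rangle_h-\langle\sigma_x\rangle_{-h}\,.
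\]
Apply this in $\Lambda_n(x)$, with $h$ the field produced by plus boundary conditions and with $g$ infinite on $F\cap\Lambda_n(x)$, so as to impose the given spins, and zero elsewhere. By monotonicity, the means of $\sigma_x$ for the two extreme completions of the boundary condition differ by at most $2\theta_n(x)$. The two corresponding outputs are ordered, and all the others lie between them.
\end{proof}

We shall use three immediate consequences. The Gibbs state is unique if $\theta_n(x)\to0$ for all $x$. If a function $\phi$ with $|\phi|\le1$ depends on the spins in a finite set $A$, then changing the couplings or the boundary conditions at distance larger than $n+1$ from $A$ changes $\langle\phi\rangle$ by at most $2\sum_{x\in A}\theta_n(x)$. The same quantity bounds $|\langle\phi;\psi\rangle|$, where the semicolon denotes the covariance, whenever $|\psi|\le1$ and $\psi$ depends only on spins at distance larger than $n$ from $A$.

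For the homogeneous model let $\chi(K):=\sum_x\langle\sigma_0\sigma_x\rangle$, which is finite for $K<K_c$ \cite{ABF}. We need the known bound
\begin{equation}\label{eq:chi}
\chi(K)\le C(K_c-K)^{-2}\qquad\text{for }K<K_c\text{ and }d\in\{2,3\}\,.
\end{equation}
For $d=2$ it follows from the exact solution \cite{MW}. For $d=3$ it is the inequality $\gamma\le2$ for the susceptibility exponent \cite{AG,FFS}: near $K_c$ the Aizenman--Graham inequality gives $\chi'\ge c\chi^2/\sum_x\langle\sigma_0\sigma_x\rangle^2$, and the infrared bound gives $\sum_x\langle\sigma_0\sigma_x\rangle^2\le C\chi^{1/2}$.

\begin{lemma}\label{lem:decay}
The following properties hold:
\begin{enumerate}
\item[(i)] $\theta_n^K\le\ee^{1-n/(4\chi(K))}$ for $K<K_c$;
\item[(ii)] if $d\le3$, then $\theta_n(x)\le C\ee^{-c\lambda^2n}$ for all $\lambda\in(0,\lambda_1]$ and all couplings;
\item[(iii)] $\Exd[\theta_n(x)]\le\theta_n^{\bar K}$, where $\tanh\bar K:=\Exd[\tanh K_e]$;
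\item[(iv)] at $K=K_c$, for each $k\ge1$ there is a site $x$ at distance $k$ from the origin such that $\langle\sigma_0\sigma_x\rangle^{\rm free}_{\Lambda_k}\ge ck^{1-d}$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:decay}]
Put $\varphi_k:=\sum_{|x|=k}\langle\sigma_0\sigma_x\rangle^{\rm free}_{\Lambda_k}$. The Simon--Lieb inequality \cite{Li} gives $\theta_n^K\le\varphi_k\theta^K_{n-k}$ for $n\ge k$. Since $\sum_k\varphi_k\le\chi$, some $k\le4\chi$ has $\varphi_k\le1/\ee$, and (i) follows. Part (ii) follows from (i), \eqref{eq:chi} and monotonicity. If $\varphi_k<1$ at $K_c$, then the same holds slightly above $K_c$, where the magnetization would vanish. This proves (iv).

As a function of $t:=\tanh K_e$ for a single edge $e$, we have
\[
\theta_n(x)=\frac{\langle\sigma_x\rangle'+t\langle\sigma_x\sigma_e\rangle'}{1+t\langle\sigma_e\rangle'}\,,
\]
where the prime refers to the plus state in $\Lambda_n(x)$ with $K_e=0$. By Griffiths' inequalities $\langle\sigma_e\rangle'\ge0$ and $\langle\sigma_x;\sigma_e\rangle'\ge0$, so this function is concave. Jensen's inequality, applied to one edge at a time, gives (iii).
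\end{proof}

\subsection{First consequences of the decay}
The next lemma is a form of the complete analyticity of Dobrushin and Shlosman \cite{DS}. We include a proof because we need the explicit bound.

\begin{lemma}\label{lem:complex}
For each $K_+<K_c$ there is $\delta>0$ with the following property. Suppose that $K_e\in[0,K_+]$ and that the complex numbers $\tilde K_e$ satisfy $|\tilde K_e-K_e|\le\delta$ for all $e$. Then for all $V$ and $\eta$ the partition function with couplings $\tilde K$ is not zero. The corresponding expectation of a function $\phi$ of $j$ spins has modulus at most $2^j\|\phi\|_\infty$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:complex}]
Let $\zeta_V^\eta$ be the ratio of the partition functions with couplings $\tilde K$ and $K$. We fix $L$ large and then $\delta$ small. We show by induction on $|V|$ that $\zeta_V^\eta\ne0$ and that $|\zeta_V^{\eta'}/\zeta_V^\eta-1|\le L^{-d}$ whenever $\eta$ and $\eta'$ differ at a single site $y\in\partial V$. For $V=\emptyset$ we have $\zeta_V^\eta=1$. Otherwise put $V':=V\setminus\Lambda_L(y)$, which is smaller than $V$. Summing over the spins $\tau$ in $V\cap\Lambda_L(y)$ gives
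\[
\zeta_V^\eta=\sum_\tau\langle\mathbf 1_\tau\rangle_V^\eta\;\zeta_{V'}^{\eta\tau}\,\big(1+O(\delta L^d)\big)\,.
\]
The factor $\zeta_{V'}^{\eta\tau}$ does not depend on $\eta_y$, and it depends on $\tau$ only through the $O(L^{d-1})$ sites at distance $L$ from $y$. By induction it equals $\zeta_*(1+O(1/L))$ for some $\zeta_*\ne0$ independent of $\tau$. Hence $\zeta_V^\eta=\zeta_*(1+O(1/L)+O(\delta L^d))\ne0$. By Lemmas~\ref{lem:DSS} and \ref{lem:decay}(i), the laws of the spins at those sites under $\eta$ and $\eta'$ are within total variation distance $CL^{d-1}\ee^{-cL}$. Therefore $|\zeta_V^{\eta'}-\zeta_V^\eta|\le C|\zeta_*|(L^{d-1}\ee^{-cL}+\delta L^d)$, which closes the induction.

For $x\in V$, the complex probability that $\sigma_x=s$ equals the real one multiplied by $(1+O(\delta))\zeta^{\eta s}_{V\setminus\{x\}}/\zeta_V^\eta$. This factor has modulus at most $2$ by what we have just proved. Conditioning on one spin at a time gives the last assertion.
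\end{proof}

By Vitali's theorem, if the couplings depend holomorphically on a parameter and remain in the range of Lemma~\ref{lem:complex}, then the infinite-volume expectations extend holomorphically in that parameter with the same bound.

\begin{proof}[Proof of Proposition~\ref{prop:smooth}]
Analyticity on $(0,\bG)$ follows from Lemma~\ref{lem:complex} and \eqref{eq:m}. On compact subsets of $(0,\bar\beta)$, Lemma~\ref{lem:decay}(i) and (iii) give $\Exd[\theta_n(x)]\le C\ee^{-cn}$, hence uniqueness and exponential decay. Put $g_n(\beta):=\sum_{e\in\Ed_0}\Exd[J_e\langle\sigma_e\rangle^+_{\Lambda_n}]$. Then $g_n\to f_\mu'$ and $|g_{n+1}-g_n|\le C\ee^{-cn}$. If $\beta$ moves by a complex amount of modulus at most $c/n^d$, then each Boltzmann weight is multiplied by a number within $1/2$ of $1$. Thus $g_n$ and $g_{n+1}$ are holomorphic and bounded on discs of that radius. The two-constants theorem and Cauchy's estimate give $|(g_{n+1}-g_n)^{(r)}|\le Cr!\,(Cn^d)^r\ee^{-cn}$, and we conclude by summing over $n$.
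\end{proof}

The same proof shows that, under Assumption~\ref{as:K}, $m_\mu$ is analytic on $(0,\lambda_1]$ and is $C^\infty$ near $0$ if $\mu\ne\delta_{J_*}$.

\section{Regularity estimates in the concentration}\label{sec:conc}

From now on $d\in\{2,3\}$. Fix laws $\mu_0\ne\delta_{J_*}$ and $\mu_1$ on $\mathcal X$, and write
\[
\mu_p:=(1-p)\mu_0+p\mu_1\,,\qquad m(\lambda,p):=m_{\mu_p}(\lambda)\,.
\]
Fix also $s_1\in(0,1)$. By Lemma~\ref{lem:decay}(i) and (iii) there is $\gamma>0$ such that
\begin{equation}\label{eq:avg}
\Exd_p[\theta_n(x)]\le C\ee^{-\gamma n}\qquad\text{for all }\lambda\in[0,\lambda_1]\text{ and }p\in[0,s_1^2]\,.
\end{equation}
The constants in this section do not depend on $\lambda$, $p$ or $\epsilon$.

\begin{proposition}\label{prop:strip}
There are $c_1>0$ and $\epsilon_1\in(0,\lambda_1)$ such that the following holds with $w(\epsilon):=c_1/\log(1/\epsilon)\le1$. For $\epsilon\in(0,\epsilon_1)$ and $\lambda\in[\epsilon,\lambda_1]$, the function $s\mapsto m(\lambda,s^2)$ extends holomorphically from $[-s_1,s_1]$ to the points at distance less than $w(\epsilon)$ from that interval. The extension is bounded by a number that does not depend on $\lambda$.
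\end{proposition}

We realize the couplings as $J_e=J_e^{\omega_e}$, where $J_e^0\sim\mu_0$, $J_e^1\sim\mu_1$ and the Bernoulli variables $\omega_e$ of parameter $p$ are all independent. The plan is to sample the spins near the origin while inspecting few of the $\omega_e$. The averaged bound \eqref{eq:avg} controls how much is inspected. The uniform bound of Lemma~\ref{lem:decay}(ii) controls how far back in time the sampler must go.

\subsection{A two-scale sampler}
Let $\lambda\in[\epsilon,\lambda_1]$ with $\epsilon$ small, and set
\[
\ell:=2\big\lceil(13d/\gamma)\log(1/\epsilon)\big\rceil\,,\qquad M:=2\lceil\epsilon^{-3}\rceil\,,\qquad\kappa:=\ee^{-\gamma\ell/4}\,.
\]
Tile $\Z^d$ by cubes of side $\ell$, called \emph{cells}, and also by cubes of side $M$, called \emph{blocks}. Colour each tiling periodically with $3^d$ ordered colours, so that cubes of the same colour are separated by at least two other cubes. For a cube $b$ of side $L$, let $b^+$ be the set of sites within distance $L/2$ of $b$.

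A cell $b$ is \emph{good} if $\sum_{x\in b}\theta_{\ell/2}(x)\le\kappa$, and \emph{bad} otherwise. This depends only on the edges that touch $b^+$, so cells of the same colour are bad independently. By \eqref{eq:avg} and Markov's inequality,
\begin{equation}\label{eq:bad}
\probd_p[b\text{ is bad}]\le\ee^{-\gamma\ell/8}\,.
\end{equation}
Let $\mathcal B$ be the union of the bad cells.

An \emph{update} $u$ resamples the spins in a finite set $V_u$, its \emph{support}, by the monotone sampler, with the current spins as boundary condition and with fresh uniform variables. It has a \emph{target} $W_u\subset V_u$ and an \emph{inner boundary} $F_u\subset\partial V_u$. A \emph{round} consists of the following $2\cdot3^d$ successive layers of updates.
\begin{itemize}
\item For each colour in turn, every good cell $b$ of that colour gives a \emph{small} update. Its support is $b^+$ minus the good cells of earlier colours. We put $W_u:=b$ and $F_u:=\partial V_u\cap b^+$.
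\item Then, for each colour in turn and every block $Q$ of that colour, remove from $Q^+\cap\mathcal B$ the blocks of earlier colours. Each connected component of what is left is the support of a \emph{large} update. We put $W_u:=V_u\cap Q$ and $F_u:=\partial V_u\cap Q^+$.
\end{itemize}
Supports in the same layer are disjoint and non-adjacent. Hence a round is well defined and preserves the Gibbs state. The construction has two further properties.
\begin{itemize}
\item[(P1)] In a round, each site belongs to exactly one target and to no later support.
\item[(P2)] Each site of $F_u$ belongs to a target in an earlier layer of the same round.
\end{itemize}

Run $N$ rounds from the all-plus configuration. We say that an update $u$ \emph{fails} if, with the actual spins on $F_u$, its output on $W_u$ is not the same for the all-plus and the all-minus choice on $\partial V_u\setminus F_u$. Condition on the couplings and on the earlier layers. The updates of a layer then fail independently. By Lemma~\ref{lem:DSS}, a small update fails with probability at most $\kappa$. By Lemma~\ref{lem:decay}(ii), a large one fails with probability at most $CM^d\ee^{-c\epsilon^2M}$, which is also at most $\kappa$ for small $\epsilon$. Consequently,
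\begin{equation}\label{eq:fail}
\probd\big[k\text{ given updates all fail}\,\big|\,J\big]\le\kappa^k\,.
\end{equation}

We compute the final spins in $\Lambda_1$ by the following recursion. To find the spin at a site $y$ at a given moment, locate the last update $u$ whose support contains $y$; we say that $u$ is \emph{visited}. If there is no such update, return the initial value.
\begin{itemize}
\item If $y\in W_u$, find the spins on $F_u$ just before $u$ and test whether $u$ fails. If it does not, the output at $y$ is known by monotonicity. If it does, find the remaining spins on $\partial V_u$ as well.
\item If $y\notin W_u$, find all the spins on $\partial V_u$ just before $u$.
\end{itemize}
The recursion has free access to the uniform variables and to $J^0$ and $J^1$. It reads $\omega$ one cell at a time, each edge being assigned to the cell of its lower endpoint. To locate and perform an update it is enough to read, adaptively, the cells within distance $C\ell$ of its support. Let $\Gamma$ be the set of cells that are read, including those that meet $\Lambda_1$.

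\begin{lemma}\label{lem:tail}
There are $c_2,j_0>0$ such that $\probd_p[|\Gamma|\ge j]\le\ee^{-c_2\ell j}$ for all $j\ge j_0$, $p\le s_1^2$ and $N$. Moreover, given $J$, the law of the final spins in $\Lambda_1$ converges to the Gibbs marginal as $N\uparrow\infty$, uniformly in $J$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:tail}]
Follow a branch of the recursion. Each step leads to an earlier layer. By (P1), the branch enters a round through a target. By (P1) and (P2), it then keeps moving through targets of that round until it meets a failed update. So a branch can leave a round only after a failure in that round, and it never makes more than $4\cdot3^d$ consecutive steps without a failure.

\smallskip\noindent\textit{The number of failures.}
Let $\mathsf n$ be the number of visited updates that fail. Join two updates if their rounds differ by at most one and their supports are within distance $CM$. Add a root, joined to the updates of the last round within distance $CM$ of the origin. For a suitable $C$, the visited failed updates and the root form a connected set. The degrees of this graph are bounded by $\Delta:=C'M^d$, and our choice of $\ell$ ensures that $\ee\Delta\le\ee^{\gamma\ell/8}$. There are at most $(\ee\Delta)^k$ connected sets consisting of the root and $k$ other vertices. Hence \eqref{eq:fail} gives
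\begin{equation}\label{eq:n}
\probd[\mathsf n\ge k\,|\,J]\le\ee^{-\gamma\ell k/8}\,.
\end{equation}
If $\mathsf n<N$, then the recursion does not reach the initial configuration, and its result would be the same for any other one. Taking an initial configuration distributed according to the Gibbs state proves the second assertion.

\smallskip\noindent\textit{The number of cells.}
Let $\mathcal M$ consist of the cell of the origin, the targets of the visited small updates that fail, and the cells that meet the support of a visited large update. Cells of the last kind are bad. Supports of large updates are connected, consecutive supports on a branch are within bounded distance, and a run of small updates without failure covers a distance at most $C\ell$. Therefore $\mathcal M$ is connected when cells within distance $C\ell$ are linked, and every cell of $\Gamma$ is within distance $C\ell$ of $\mathcal M$. In particular $|\Gamma|\le C|\mathcal M|$.

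Suppose that $|\mathcal M|=j\ge4$. Then either $\mathsf n\ge j/4$, or at least $j/2$ cells of $\mathcal M$ are bad. In the second case at least $3^{-d}j/2$ of the bad cells have the same colour. There are at most $C^j$ choices for $\mathcal M$ and for these cells. By \eqref{eq:bad} and \eqref{eq:n},
\[
\probd_p[|\mathcal M|=j]\le\ee^{-\gamma\ell j/32}+C^j\ee^{-3^{-d}\gamma\ell j/16}\,.
\]
Since $\ell$ is large, the first assertion follows.
\end{proof}

\subsection{Complex concentrations}
\begin{proof}[Proof of Proposition~\ref{prop:strip}]
Let $\Phi:=\sum_{e\in\Ed_0}\partial_\lambda K_e\,\sigma_e$, evaluated on the spins after $N$ rounds. It depends on finitely many $\omega_e$, so $P_N(p):=\Exd_p[\Phi]$ is a polynomial. By Lemma~\ref{lem:tail}, $P_N(p)\to m(\lambda,p)$ for $p\in[0,s_1^2]$. By Vitali's theorem it suffices to bound $P_N(s^2)$ in the stated region, uniformly in $N$ and $\lambda$.

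Put $w:=w(\epsilon)$ and let $|s-s_0|<w$ with $s_0\in[-s_1,s_1]$. Take $p:=\max\{s_0^2,w^2\}\le s_1^2$, so that $|s^2-p|\le4w\sqrt p$. Define
\[
R:=\prod_{e\text{ read}}\Big(\frac{s^2}{p}\Big)^{\omega_e}\Big(\frac{1-s^2}{1-p}\Big)^{1-\omega_e}\,.
\]
Once the other random variables are fixed, the recursion is a finite decision tree for $\omega$ that does not depend on $p$. Summing over its leaves gives $P_N(s^2)=\Exd_p[\Phi R]$. The mean square modulus of a single factor of $R$ is
\[
a:=1+\frac{|s^2-p|^2}{p(1-p)}\le1+\frac{16w^2}{1-s_1^2}\,.
\]
The squared modulus of such a factor, divided by $a$, is a probability density for $\omega_e$. Since $d\ell^d|\Gamma|$ variables are read, another sum over the leaves gives $\Exd_p[|R|^2a^{-d\ell^d|\Gamma|}]=1$. The Cauchy--Schwarz inequality now yields
\[
|P_N(s^2)|\le C\sum_{j\ge1}a^{d\ell^dj/2}\,\probd_p[|\Gamma|=j]^{1/2}\,.
\]
As $d\le3$ and $w\ell\le Cc_1$, we have $d\ell^d\log a\le Cc_1^2\ell$. This is at most $c_2\ell/2$ if $c_1$ is small. By Lemma~\ref{lem:tail} the series is then bounded by $C\ee^{C\ell}$.
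\end{proof}

\section{Transport of analyticity to zero concentration}\label{sec:transport}

We keep the notation of Section~\ref{sec:conc}.

\begin{proposition}\label{prop:transport}
Suppose that the set of $p\in(0,1)$ for which $\mu_p$ is regular is not polar. Then there are $r>0$ and holomorphic functions $m_0,m_1,\dots$ on $D(r)$ such that
\begin{equation}\label{eq:series}
m(\lambda,p)=\sum_{k\ge0}m_k(\lambda)p^k\qquad\text{for }0<\lambda<r\text{ and }0\le p<r\,.
\end{equation}
In particular, $\mu_0$ is regular.
\end{proposition}

The important point is that the radius $r$ does not depend on $k$. The proof iterates the following lemma.

\begin{lemma}\label{lem:step}
There is an absolute constant $C_0$ with the following property. Let $r\in(0,\epsilon_1)$, $\alpha\in(0,1/10]$, $w:=w(\alpha r)$ and $t\in[0,s_1]$. Let $S$ be a compact subset of $[-s_1,s_1]\cap[t-w/2,t+w/2]$. Assume that:
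\begin{enumerate}
\item[(i)] the functions $m(\cdot,s^2)$ with $s\in S$ extend holomorphically from $(0,r)$ to $D(r)$, with a common bound;
\item[(ii)] $S$ carries a measure $\rho$ with $\rho(S)\ge C_0\sqrt\alpha$ and $\int\log\frac{2w}{|z-s|}\,\rho(\mathrm ds)\le1$ whenever $|z-t|<w$.
\end{enumerate}
Then there is a bounded holomorphic function on $D(\alpha r)\times\{s:|s-t|<2w/3\}$ that equals $m(\lambda,s^2)$ at the real points with $\lambda>0$ and $|s|\le s_1$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:step}]
Let $T_k$ be the Chebyshev polynomials of the interval $I:=[\alpha r,r/2]$. For $R>1$ let $\mathcal O_R$ be the Bernstein ellipse of $I$ with parameter $R$, on which $|T_k|\le R^k$. Let $a_k(s)$ be the Chebyshev coefficients of $m(\cdot,s^2)$ on $I$. They are integrals of $m(\lambda,s^2)$ over $\lambda\in I$. By Proposition~\ref{prop:strip} they are holomorphic on the disc $U:=\{|s-t|<w\}$ and bounded there by some $L$ independent of $k$. Since the closure of $\mathcal O_2$ lies in $D(r)$, assumption (i) and Bernstein's estimate give $|a_k|\le L2^{-k}$ on $S$, after enlarging $L$.

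Let $v$ be the Green potential of $\rho$ in $U$. It is harmonic in $U\setminus S$ and vanishes on $\partial U$. The Green function of $U$ is at most $\log(2w/|z-s|)$, so $v\le1$ by (ii). It is bounded below by an absolute constant when $|s-t|\le w/2$ and $|z-t|\le2w/3$, so $v(z)\ge c\rho(S)$ for such $z$. The maximum principle for the subharmonic function $\log|a_k/L|+(k\log2)v$ on $U\setminus S$ gives
\[
|a_k(z)|\le L\,2^{-c\rho(S)k}\qquad\text{for }|z-t|\le2w/3\,.
\]

The disc $D(\alpha r)$ lies within distance $2\alpha r$ of the left endpoint of $I$. Hence it is contained in an ellipse $\mathcal O_R$ with $\log R\le C\sqrt\alpha$. If $C_0$ is large, the series $\sum_ka_k(s)T_k(\lambda)$ converges uniformly on $\mathcal O_R\times\{|s-t|<2w/3\}$. For real $s$ with $|s|\le s_1$ its sum equals $m(\lambda,s^2)$ on $I$. It then does so on $(0,r/2]$, because $m(\cdot,s^2)$ is real analytic there.
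\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:transport}]
For an integer $n>1/\lambda_1$ let $S_n$ be the set of $s\in[1/n,1-1/n]$ for which $m(\cdot,s^2)$ extends holomorphically from $(0,1/n)$ to $D(1/n)$ with bound $n$. By Montel's theorem and the continuity of $m$ in $p$, this set is compact. Countable unions of polar sets are polar, and bi-Lipschitz maps preserve polarity, so some $S_n$ is not polar. Its equilibrium measure $\rho_*$ is a probability measure with bounded logarithmic potential \cite{Ra}. We take $s_1:=1-1/(2n)$ and fix $r_0<\min\{1/n,\epsilon_1\}$.

\smallskip\noindent\textit{The first step.}
Let $\alpha_0$ be small and put $r_1:=\alpha_0r_0$ and $w_0:=w(r_1)\le1/(2n)$. There is $t_0\in S_n$ such that the interval $[t_0-w_0/2,t_0+w_0/2]$ has $\rho_*$-mass at least $cw_0$. A fixed multiple of the restriction of $\rho_*$ to this interval satisfies the potential bound in Lemma~\ref{lem:step}(ii). Its mass is at least $c/\log(1/(\alpha_0r_0))$, which exceeds $C_0\sqrt{\alpha_0}$ when $\alpha_0$ is small enough. Thus $m(\lambda,s^2)$ has a bounded extension to $D(r_1)\times\{|s-t_0|<2w_0/3\}$.

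\smallskip\noindent\textit{The iteration.}
On an interval of length $w/2$, a suitable absolute multiple of $\mathrm ds/w$ satisfies Lemma~\ref{lem:step}(ii) with an absolute value of $\alpha$. With this $\alpha$ define, for $j\ge1$,
\[
r_{j+1}:=\alpha r_j\,,\qquad w_j:=w(r_{j+1})\,,\qquad t_j:=\max\{t_{j-1}-w_{j-1}/2,\,0\}\,.
\]
Suppose that there is a bounded extension to $D(r_j)\times\{|s-t_{j-1}|<2w_{j-1}/3\}$. Since $w_j\le w_{j-1}$, the interval $S:=[t_j,t_j+w_j/2]$ lies in the second factor and in $[0,s_1]$. Lemma~\ref{lem:step} therefore gives a bounded extension to $D(r_{j+1})\times\{|s-t_j|<2w_j/3\}$.

Now $w_j\ge c/(j+C)$, so $\sum_jw_j=\infty$ and $t_j=0$ for some finite $j$. We obtain a holomorphic extension of $m(\lambda,s^2)$ to a bidisc centred at $(0,0)$. It is even in $s$, and its Taylor expansion in $s$ is \eqref{eq:series}.
\end{proof}

\section{The expansion at zero concentration}\label{sec:zero}

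We now take $\mu_0=\delta_{J_0}$ with $J_0\ne J_*$, and $\mu_1=\delta_{J_*}$. Put $K_0:=K(\lambda,J_0)$ and $K_*:=K(\lambda,J_*)$. For a finite set $B\subset\Ed$, let $\langle\cdot\rangle_B$ be the infinite-volume Gibbs state with coupling $K_*$ on $B$ and $K_0$ elsewhere. Define
\[
z_B(\lambda):=\Big\langle\exp\Big\{(K_*-K_0)\sum_{e\in B}\sigma_e\Big\}\Big\rangle_\emptyset\,.
\]
This is the factor by which the bonds of $B$ change the partition function. The background is subcritical at $\lambda=0$, so Lemma~\ref{lem:complex} provides a disc $D_0$ centred at $0$ on which all the $z_B$ are holomorphic and
\begin{equation}\label{eq:zbound}
|z_B|\le C^{|B|}\,.
\end{equation}
We take $D_0$ so small that the background is uniformly subcritical on its real diameter. There $z_{B_1\cup B_2}-z_{B_1}z_{B_2}$ is a covariance, which decays exponentially in the distance between the disjoint sets $B_1$ and $B_2$. By \eqref{eq:zbound} and the two-constants theorem, on each compact subset of $D_0$
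\begin{equation}\label{eq:factor}
|z_{B_1\cup B_2}-z_{B_1}z_{B_2}|\le C_k\,\ee^{-c\dist(B_1,B_2)}\qquad\text{if }|B_1|+|B_2|\le k\,.
\end{equation}

\subsection{Zeros cannot cancel}
\begin{lemma}\label{lem:nocancel}
If the conclusion of Proposition~\ref{prop:transport} holds with $D(r)\subset D_0$, then no $z_B$ vanishes in $D(r)$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:nocancel}]
For a function $g$ of finite sets of edges put $\nabla_Ag:=\sum_{B\subset A}(-1)^{|A\setminus B|}g(B)$. We shall verify below that, for $k\ge1$ and $\lambda\in(0,r)$,
\begin{equation}\label{eq:mk}
m_k(\lambda)=\sum_{[A]:\,|A|=k}\ \sum_{B\subset A}(-1)^{|A\setminus B|}\,\frac{z_B'(\lambda)}{z_B(\lambda)}\,,
\end{equation}
where $[A]$ runs over the translation classes of sets of $k$ edges.

Suppose that some $z_B$ vanishes in $D(r)$. Let $k$ be the least cardinality of such a set, and let $\lambda_*\in D(r)$ be a zero of a set of that cardinality. Choose discs $D'\Subset D''\Subset D(r)$ centred at $0$ with $\lambda_*\in D'$.

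A set $A$ of at most $k$ edges and of large diameter splits into two non-empty parts $A_1$ and $A_2$ at distance at least $\diam(A)/(2k)$. There are only finitely many classes of bounded diameter. Hence \eqref{eq:factor} and induction on the cardinality show that $|z_B|$ is bounded below on $D''$, uniformly over $|B|<k$. If $|A|=k$ and $\diam(A)$ is large, it follows that for every $B\subset A$
\[
z_B=z_{B\cap A_1}\,z_{B\cap A_2}\big(1+O(\ee^{-c\diam(A)/k})\big)\qquad\text{on }D''\,.
\]
Take logarithmic derivatives and note that $\nabla_A$ annihilates the functions of $B\cap A_1$ alone and those of $B\cap A_2$ alone. By Cauchy's estimate, the term of \eqref{eq:mk} indexed by $[A]$ is holomorphic on $D'$ and is $O(\ee^{-c\diam(A)/k})$ there. The number of classes of a given diameter grows polynomially. So the series \eqref{eq:mk} defines a meromorphic function on $D'$, with only finitely many singular terms.

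By the minimality of $k$, poles come only from the terms with $B=A$, and all of these carry a plus sign. The residue at $\lambda_*$ is the sum over $[A]$ of the orders of vanishing of $z_A$ at $\lambda_*$, so it is at least $1$. But this meromorphic function agrees on a real interval with the holomorphic function $m_k$, a contradiction.

\smallskip\noindent\textit{The identity \eqref{eq:mk}.}
Fix $\lambda>0$; the constants may now depend on $\lambda$. Put $g_e(B):=\partial_\lambda K_e\,\langle\sigma_e\rangle_B$. By Lemmas~\ref{lem:DSS} and \ref{lem:decay}(ii), changing the couplings at distance more than $n$ from $e$ changes $g_e$ by at most $C\ee^{-cn}$, uniformly in the other couplings. Considering the edge of $A$ farthest from $e$, we get
\begin{equation}\label{eq:nabla}
|\nabla_Ag_e|\le C2^{|A|}\ee^{-c\diam(A\cup\{e\})}\,.
\end{equation}
If strong bonds are allowed only inside $\Lambda_n$, then $m(\lambda,p)$ changes by at most $C\ee^{-cn}$ and becomes the polynomial
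\[
\sum_{e\in\Ed_0}\ \sum_{A\text{ inside }\Lambda_n}p^{|A|}\,\nabla_Ag_e\,.
\]
Its terms of degree larger than $k$ add up to at most $C\sum_{j>k}(Cpn^d)^j$. Taking $n:=\lceil(\log p)^2\rceil$, letting $p\downarrow0$ and using \eqref{eq:nabla}, we identify the coefficients in \eqref{eq:series}:
\[
m_k(\lambda)=\sum_{e\in\Ed_0}\sum_{|A|=k}\nabla_Ag_e=\sum_{[A]:\,|A|=k}\ \sum_{e\in\Ed}\nabla_Ag_e\,.
\]
The second equality is translation invariance. Finally, $z_B'/z_B=\sum_{e\in\Ed}(g_e(B)-g_e(\emptyset))$. This is obtained by differentiating in finite volume, and it passes to the limit because the summands decay exponentially in $\dist(e,B)$, uniformly in the volume. Since $\nabla_A$ annihilates constants, \eqref{eq:mk} follows.
\end{proof}

\subsection{Zeros accumulate at the Griffiths point}
For $d=2$ the next lemma could be deduced from Onsager's formula. We give an argument that needs no information on the critical behaviour of the homogeneous free energy.

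\begin{lemma}\label{lem:zeros}
Every disc $D(r)\subset D_0$ contains a zero of some $z_B$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:zeros}]
We shall construct, for each large $k$, a set $B$ with $|B|\le Ck^d$ and edges $e,e'\notin B$ at distance $2k$ such that
\begin{equation}\label{eq:cov}
\langle\sigma_e;\sigma_{e'}\rangle_B\ge k^{-C}\qquad\text{at }\lambda=0\,.
\end{equation}
This proves the lemma as follows. If no $z_B$ vanishes in $D(r)$, then each has a holomorphic logarithm that is real on the real axis. By \eqref{eq:zbound} and the Borel--Carath\'eodory inequality, $|\log z_B|\le C|B|$ on $D(r/2)$. Hence
\[
\Xi:=\log z_{B\cup\{e,e'\}}-\log z_{B\cup\{e\}}-\log z_{B\cup\{e'\}}+\log z_B
\]
is holomorphic and bounded by $Ck^d$ on $D(r/2)$. For real $\lambda$, with $t:=\tanh(K_*-K_0)>0$,
\[
\Xi=\log\bigg(1+\frac{t^2\langle\sigma_e;\sigma_{e'}\rangle_B}{(1+t\langle\sigma_e\rangle_B)(1+t\langle\sigma_{e'}\rangle_B)}\bigg)\,.
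\]
By Lemma~\ref{lem:decay}(ii), $|\Xi|\le C\ee^{-ck}$ on $[r/8,r/4]$. The two-constants theorem gives $|\Xi(0)|\le Ck^d\ee^{-ck}$, which contradicts \eqref{eq:cov} for large $k$.

\smallskip\noindent\textit{The bound \eqref{eq:cov}.}
Take $\lambda=0$, so that $K_*=K_c>K_0$. We use the random-cluster representation and its standard properties: the FKG inequality, monotonicity in the couplings and in the boundary conditions, and finite energy \cite{Gm}. The set $B$ will consist of two critical regions joined by two distant bridges.

Let $\mathbf u$ and $\mathbf v$ be two coordinate vectors. By Lemma~\ref{lem:decay}(iv) and symmetry, each face of $\Lambda_k$ contains a site that is connected to the origin with probability at least $ck^{1-d}$ under the free critical measure in $\Lambda_k$. Let $x$ be such a site on the face $x\cdot\mathbf v=k$, and put
\[
Q:=\Lambda_k\cup\Lambda_k(2k\mathbf u)\,,\qquad x':=x+2k\mathbf u\,.
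\]
Connect $x$ to $0$, then $0$ to the common face of the two boxes, then by reflection that site to $2k\mathbf u$, and finally $2k\mathbf u$ to $x'$. By the FKG inequality, $x\leftrightarrow x'$ has probability at least $ck^{4-4d}$ under the free critical measure in $Q$.

Let $n:=\lceil A\log k\rceil$, with $A$ a large constant, and denote by a bar the reflection in the hyperplane $\{y\cdot\mathbf v=k+n+1/2\}$. Join $x$ to $\bar x$ and $x'$ to $\bar x'$ by straight segments, and let $e=\{a,\bar a\}$ and $e'=\{a',\bar a'\}$ be their middle edges. Let $B$ consist of the edges inside $Q$, those inside $\bar Q$, and those of the two segments other than $e$ and $e'$. Write $\mathsf P$ for the random-cluster measure associated with $\langle\cdot\rangle_B$.

Let $\mathcal A$ be the event that $x\leftrightarrow x'$ inside $Q$, that $\bar x\leftrightarrow\bar x'$ inside $\bar Q$, that the edges of $B$ on the segments are open, and that all other edges touching an inner site of a segment are closed. By monotonicity and finite energy,
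\[
\mathsf P[\mathcal A]\ge ck^{8-8d}\ee^{-Cn}\ge k^{-C}\,.
\]
On $\mathcal A$ the four half-segments are dead ends. An open path from $Q$ to $\bar Q$ must then visit a site $y$ at distance exactly $n$ from $Q$, and must leave $\Lambda_{n-1}(y)$ along edges of coupling $K_0$. This box is disjoint from $Q$ and $\bar Q$. Comparing with the wired measure of coupling $K_0$, the conditional probability of such a path given $\mathcal A$ is at most $Ck^d\theta^{K_0}_{n-1}$. By Lemma~\ref{lem:decay}(i) this is at most $1/2$ if $A$ is large. Therefore the event
\[
\mathcal A':=\{a\leftrightarrow a',\ \bar a\leftrightarrow\bar a',\ a\not\leftrightarrow\bar a\}
\]
has probability at least $k^{-C}$.

The correlation $\langle\sigma_e\sigma_{e'}\rangle_B$ is the probability that every cluster contains an even number of the sites $a,\bar a,a',\bar a'$. This event contains the two disjoint events $\{a\leftrightarrow\bar a,\ a'\leftrightarrow\bar a'\}$ and $\mathcal A'$. By the FKG inequality the first has probability at least $\langle\sigma_e\rangle_B\langle\sigma_{e'}\rangle_B$. Thus $\langle\sigma_e;\sigma_{e'}\rangle_B\ge\mathsf P[\mathcal A']$, which is \eqref{eq:cov}.
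\end{proof}

\subsection{Proofs of the main results}
\begin{proof}[Proof of Theorem~\ref{th:main}]
Under Assumption~\ref{as:K}, suppose that $(1-p)\delta_{J_0}+p\,\delta_{J_*}$ is regular for a non-polar set of $p$. Proposition~\ref{prop:transport} and Lemma~\ref{lem:nocancel} give a disc centred at $0$ in which no $z_B$ vanishes. This contradicts Lemma~\ref{lem:zeros}. The theorem is the case $K(\lambda,J)=(\bG-\lambda)J$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:mixture}]
The first assertion is the contrapositive of the last statement of Proposition~\ref{prop:transport}, with $\mu_0=\mu$ and $\mu_1=\nu$. For the second, let $J_*$ be the largest element of the finite set and let $J_0$ be another one. If there are no further elements, Theorem~\ref{th:main} applies. Otherwise write a law with full support as
\[
(1-q)\big[(1-p)\delta_{J_0}+p\,\delta_{J_*}\big]+q\nu\,,
\]
with $\nu$ supported on the remaining elements. For every $\nu$ and almost every $p$, this law is singular for almost every $q$. As in the proof of Proposition~\ref{prop:transport}, the regular laws form a countable union of compact sets, so Fubini's theorem applies.
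\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:2d}]
The assertions about $(0,K_c/J_*]$ are contained in Proposition~\ref{prop:smooth} and Theorem~\ref{th:main}. By Kramers--Wannier duality, $f_\mu(\beta)-\Exd[\log\sinh2\beta J_e]$ is the free energy of the Ising model on the dual lattice with the i.i.d.\ couplings $\operatorname{artanh}(\ee^{-2\beta J_e})$. For $\beta>K_c/J_0$ all these couplings are smaller than $K_c$, so $f_\mu$ is analytic by Lemma~\ref{lem:complex}. The function
\[
K(\lambda,J):=\operatorname{artanh}\big(\ee^{-2(K_c/J_0+\lambda)J}\big)
\]
satisfies Assumption~\ref{as:K} on $\mathcal X=\{J_0,J_*\}$, with $J_0$ as the distinguished point. Hence $f_\mu$ is $C^\infty$ near $K_c/J_0$, by the remark that ends Section~\ref{sec:basic}. The proof of Theorem~\ref{th:main}, with $1-p$ in place of $p$, shows that it is not analytic there unless $p$ belongs to a second polar set.
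\end{proof}

\end{document}
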